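\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\Co}{\mathbb{C}}
\newcommand{\dbar}{\overline\partial}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\supp}{\mathrm{supp}\,}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Proposition}[Th]{Proposition}
\newtheorem{Corollary}[Th]{Corollary}
\title{On Holomorphic $L_{2}$ Forms and the Grauert--Riemenschneider Theorem
for Weakly Pseudoconvex Manifolds and Their Coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the $L_2$ existence theorem of H\"ormander and Demailly and the
vanishing theorem of Grauert and Riemenschneider hold on a weakly 1-complete
manifold as soon as there is strict positivity at one point. No K\"ahler metric
is assumed. As an application, the theorems of Gromov--Henkin--Shubin and Brudnyi
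on coverings of strongly pseudoconvex manifolds are extended, for forms of top
degree, to domains with a plurisubharmonic defining function and a single
strongly pseudoconvex boundary point.
\end{abstract}

\section{Introduction.}

{\bf 1.1.} Throughout, the underlying manifolds are connected and of complex
dimension $n\geq2$. We write $dd^c=i\partial\dbar$, ``psh'' for
``plurisubharmonic'', and $K$ or $K_X$ for the canonical bundle. A manifold $X$
is {\em weakly 1-complete} if it has a smooth psh exhaustion function. A smooth
closed real $(1,1)$-form is {\em quasi-positive} if it is semipositive everywhere
and positive definite at one point at least. A line bundle is semipositive,
respectively quasi-positive, if it has a smooth hermitian metric with such a
curvature form. For instance, the trivial bundle is quasi-positive if $X$ has a
smooth psh function which is strictly psh at one point.

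The main example is a domain
\begin{equation}\label{dom}
M=\{\rho<0\}\subset\subset N,\qquad d\rho\neq0\ \text{on}\ bM,\qquad
\rho\ \text{smooth, and psh near}\ bM.
\end{equation}
Every strongly pseudoconvex manifold with smooth boundary has this form.
Composing $\rho$ with a convex function and shrinking $N$, we may assume that
$\rho$ is psh on $N$ and that $N$ is the union of $M$ and a collar. Then $M$ is
weakly 1-complete. The form $dd^ce^{\rho}$ is semipositive, and it is positive at
each {\em strongly pseudoconvex point} of $bM$, i.e., wherever the Levi form is
positive definite on the complex tangent space.

Let $r:N'\to N$ be an unbranched covering, not necessarily regular. Primes denote
preimages under $r$, and bundles and metrics are lifted to $N'$ without change of
notation. For a hermitian line bundle $V$ on $N$, let $H^2(M',V)$ be the space of
square integrable holomorphic sections of $V$ over $M'$, and let $l_2(z',V)$ be
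the space of square summable sections over the fibre $z'=r^{-1}(z)$. We omit $V$
when it is trivial. We call $y\in bM'$ a {\em peak point} of $H^2(M',V)$ if some
element of this space is unbounded, but is bounded off each neighbourhood of $y$.

For strongly pseudoconvex $M$ and regular coverings, Gromov, Henkin and Shubin
[GHS] showed that $H^2(M')$ has infinite von Neumann dimension. Brudnyi [Br]
removed the group action. In his theorem $C_M$ is the union of the compact
subvarieties of $M$ of positive dimension.

\medskip
\noindent{\bf Theorem} ([Br]). {\em Let $M$ be strongly pseudoconvex.
\begin{itemize}
\item[(a)] For distinct $z_1,\dots,z_m\in M\setminus C_M$ the restriction map
$H^2(M')\to\bigoplus_i l_2(z_i')$ is onto.
\item[(b)] All points of $bM'$ are peak points of $H^2(M')$.
\end{itemize}}

Both proofs use positivity along the entire boundary. In [GHS] it gives
estimates for the $\dbar$-Neumann problem; weakly pseudoconvex $M$ are also
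treated there if a strictly psh function exists near $bM$. In [Br] it gives the
Remmert reduction, and with it a complete K\"ahler metric off $C_M$. One then
constructs holomorphic $n$-forms and converts them into functions.

What remains if there is positivity at only one point? For compact manifolds this
is the conjecture of Grauert and Riemenschneider [GR], proved by Siu [S1], [S2]
and Demailly [D2]: a compact manifold with a quasi-positive line bundle $F$ is
Moishezon, and hence $H^q(X,K\otimes F)=0$ for $q\geq1$. Siu [S2] proposed an
analogue for domains: a smooth pseudoconvex domain with one strongly
pseudoconvex boundary point should carry a holomorphic function unbounded near
that point. For real analytic boundaries in surfaces see [DO].

The noncompact results known to us need one of two further hypotheses. The
spectral method of Siu and Demailly needs positivity outside a compact set, which
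makes the cohomology finite-dimensional; see [Bo], [MM], and [TCM] for coverings.
The $L_2$ method needs a K\"ahler metric, at least off an analytic set; see [N],
[T], [D1], and the recent interpolation theorem for $n$-forms of Kusakabe and
Ohsawa [KO]. We show that neither hypothesis is necessary.

\medskip
\noindent{\bf 1.2.} Let $L$ be a hermitian line bundle with curvature
$\gamma\geq0$. An $L$-valued $(n,0)$-form $f$ defines a density $|f|^2$, with no
metric on the manifold involved. For an $(n,1)$-form $g=f\wedge\zeta$ we put
$|g|_\gamma^2=H|f|^2$, where $H\in[0,\infty]$ is the least number with
$i\overline\zeta\wedge\zeta\leq H\gamma$.

\begin{Th}\label{te1}
Let $X$ be a noncompact weakly 1-complete manifold which carries a quasi-positive
form. Let $X'$ be any covering of $X$, and let $L$ be a line bundle on $X'$ with a
smooth metric of curvature $\gamma\geq0$. For every smooth $\dbar$-closed
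$L$-valued $(n,1)$-form $g$ with $\int_{X'}|g|^2_\gamma<\infty$ there is an
$L$-valued $(n,0)$-form $f$ such that
$$
\dbar f=g,\qquad \int_{X'}|f|^2\leq\int_{X'}|g|^2_\gamma .
$$
\end{Th}

For K\"ahler $X$ this is Demailly's form [D1] of H\"ormander's theorem. The next
result is the Grauert--Riemenschneider theorem for noncompact manifolds.

\begin{Th}\label{te2}
Let $X$ be a noncompact weakly 1-complete manifold and $F$ a quasi-positive line
bundle on $X$.
\begin{itemize}
\item[(a)] $H^q(X,K\otimes F\otimes E)=0$ for all $q\geq1$ and all Nakano
semipositive vector bundles $E$.
\item[(b)] If the curvature of $F$ is positive at $z$, then for large $k$ ratios
of global sections of $K\otimes F^k$ give local coordinates at $z$. In
particular, $X$ has $n$ algebraically independent meromorphic functions.
\end{itemize}
\end{Th}

We do not know an earlier proof of (a) even for K\"ahler $X$. For compact $X$,
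applying the theorem to $X\times\Co$ gives back the theorem of Siu and Demailly.

\begin{Corollary}\label{cor}
Suppose that a weakly 1-complete manifold $X$ has a smooth psh function which is
strictly psh at one point. Then $H^q(X,K)=0$ for $q\geq1$ and
$H^q_c(X,{\cal O})=0$ for $q<n$. Consequently $X$ has one end, and holomorphic
functions extend across every compact set with connected complement.
\end{Corollary}

For the last assertion in the K\"ahler case compare [NR]. We return to coverings.
The {\em core} ${\mathfrak c}(M)$ is the set of points at which no smooth psh
function on $M$ that is bounded above is strictly psh, see [HST]. It is a proper
closed subset of $M$ as soon as $bM$ has one strongly pseudoconvex point.

\begin{Th}\label{te3}
Let $M$ be as in {\rm(\ref{dom})}, let $M'$ be any covering of $M$, and let $L$ be
a semipositive line bundle on $N$, for instance the trivial one.
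\begin{itemize}
\item[(a)] For distinct $z_1,\dots,z_m\in M\setminus{\mathfrak c}(M)$ the
restriction map $H^2(M',K\otimes L)\to\bigoplus_i l_2(z_i',K\otimes L)$ is onto.
\item[(b)] Every point of $bM'$ lying over a strongly pseudoconvex point is a
peak point of $H^2(M',K\otimes L)$.
\end{itemize}
\end{Th}

The same conclusions follow for the space of functions $H^2(M')$ in two cases.
If $K^{-1}$ is semipositive, take $L=K^{-1}$. If $K^{-1}$ has a holomorphic
section on $N$ which does not vanish at the points concerned, multiply by it.
For strongly pseudoconvex $M$ the Remmert reduction provides such sections off
$C_M$ and shows that ${\mathfrak c}(M)=C_M$. Thus Theorem \ref{te3} contains the
theorem of [Br]. Finally, we obtain Siu's statement for $n$-forms.

\begin{Th}\label{te4}
Let $M\subset\subset N$ be a weakly 1-complete domain whose boundary is smooth
and strongly pseudoconvex near a point $x$. For every semipositive line bundle
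$L$ on $N$, some holomorphic section of $K\otimes L$ over $M$ is unbounded in
each neighbourhood of $x$. If $K^{-1}$ is semipositive, some holomorphic function
on $M$ has this property.
\end{Th}

We make no claim about functions when nothing is assumed on $K$, nor about Levi
pseudoconvex domains without a psh exhaustion. For the latter Corollary
\ref{cor} fails, as a variant of the example in [DF] shows. Let $N$ be the
quotient of $(\Co^2\setminus\{0\})\times{\mathbb P}^1$ by $(z,t)\mapsto(2z,4t)$,
and let $M\subset N$ be given by ${\rm Re}\,t>|z|^2$. Its boundary is smooth and
pseudoconvex, and strongly so where $t\neq\infty$. But $M$ is the complement of a
curve in a Stein threefold, so $H^1(M,K)\neq0$.

\medskip
\noindent{\bf 1.3.} The main step is Proposition \ref{key}. It says that
positivity at one point spreads to uniform positivity outside the set where a
normalized quasi-psh function is very negative. This set need not be analytic or
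even closed, but it can be cut off at a small cost in the $L_2$ estimate. On
the rest of the manifold the metrics we use are almost K\"ahler.

Several ideas are borrowed. The use of Monge--Amp\`ere equations to produce
positive currents goes back to Demailly and P\u aun [DP]. Combining it with
duality, as in Lamari [L], and with the Cauchy--Schwarz inequality is due to
Chiose [Ch]. We avoid the torsion terms of a hermitian metric by passing to
an envelope, as Guedj and Lu do in [GL]. The smoothing is that of B\l ocki and
Ko\l odziej [BK], and the cut-off imitates the removal of analytic sets in [D1].

\section{Auxiliary Results.}

{\bf 2.1.} In sections 2.1--2.4, $X$ is noncompact, $\varphi\geq0$ is a smooth psh
exhaustion of $X$, and $\theta$ is a quasi-positive form. We fix a hermitian
metric $\omega$ on $X$, not assumed closed, and a coordinate ball
$B\subset\subset X$ on which $\theta>0$. Volumes and $L_p$ norms of functions
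refer to $\omega^n$. For $c>\sup_B\varphi$ let $X_c$ be the component of
$\{\varphi<c\}$ which contains $B$. These relatively compact domains exhaust $X$.

A function $w$ is {\em $\theta$-psh} if it is locally the sum of a psh and a
smooth function and $\theta+dd^cw\geq0$. For bounded $w$ we write
$\MA(w)=(\theta+dd^cw)^n$ in the sense of [BT]. We use the following standard
facts, see [D3, Ch.~III] and [GZ]. They apply to forms which are not closed
because every smooth form is locally at most $dd^c(C|z|^2)$.

\begin{itemize}
\item[(P1)] (Chern--Levine--Nirenberg.) Let $\alpha=\theta_0+dd^cu\geq0$ be smooth
near a compact set $Z$. Then $\int_Z(\alpha+\omega)^n$ is bounded in terms of
bounds for $|\theta_0|_\omega$ and $|u|$ on a fixed neighbourhood of $Z$.
\item[(P2)] Let $\Omega\supset\supset B$ be a domain. Consider a family of
$(\theta+\omega)$-psh functions $w$ on $\Omega$ which is uniformly bounded above
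and for which $\sup_Bw$ is bounded below. It is relatively compact in
$L_{1,loc}(\Omega)$. For each compact $Z\subset\Omega$ there are $a_0,C>0$ with
$\int_Ze^{-a_0w}\omega^n\leq C$ for all its members.
\item[(P3)] If $w_1\leq w_2$ are bounded and $\theta$-psh, then
$\MA(w_1)\leq\MA(w_2)$ on the set $\{w_1=w_2\}$. If two bounded $\theta$-psh
functions on $\Omega$ agree outside a compact set, then their Monge--Amp\`ere
measures have the same total mass. (The second statement is Stokes' theorem and
uses $d\theta=0$.)
\end{itemize}

\begin{Lm}\label{env}
Let $\Omega\subset\subset X$ be open and $u\in C^\infty(\overline\Omega)$. Let $w$
be the upper envelope of the $\theta$-psh functions on $\Omega$ which are at most
$u$. Then $w$ is bounded and $\theta$-psh, $\theta+dd^cu\geq0$ at all points of
$\{w=u\}$, and
$$
\MA(w)\leq{\bf 1}_{\{w=u\}}(\theta+dd^cu)^n .
$$
\end{Lm}
{\bf Proof.} Constants are $\theta$-psh, so $w$ is bounded. The upper
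regularization of $w$ is at most $u$, so it equals $w$. By balayage [BT], $\MA(w)$
vanishes on the open set $\{w<u\}$. At a point of $\{w=u\}$ the smooth function
$u$ touches $w$ from above, and the sub-mean value inequality gives
$\theta+dd^cu\geq0$ there. Hence, in a chart and for $s>0$, the function
$u+s|z|^2$ is $\theta$-psh near $\{w=u\}$. By (P3), on this set
$$
\MA(w)\leq\MA(w+s|z|^2)\leq(\theta+dd^cu+s\,dd^c|z|^2)^n .
$$
Let $s\to0$. \hfill$\Box$

\medskip
\noindent{\bf 2.2.} Let $\Omega=X_c$, where $c$ is a regular value of $\varphi$.
Then $\overline\Omega$ is a compact manifold with nonempty smooth boundary. We
use the theorem of Guan and Li [GuL, Th.~1.1] in the following form. Let $\beta$
be a smooth real $(1,1)$-form and $h(z,u)$ a smooth positive function, increasing
in $u$. Suppose that $\underline u\in C^\infty(\overline\Omega)$ vanishes on
$b\Omega$ and satisfies $\beta+dd^c\underline u>0$ and
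$(\beta+dd^c\underline u)^n\geq h(z,\underline u)\,\omega^n$. Then there is
$u\in C^\infty(\overline\Omega)$ with $u\geq\underline u$, $u|_{b\Omega}=0$,
$\beta+dd^cu>0$ and $(\beta+dd^cu)^n=h(z,u)\,\omega^n$.

\begin{Lm}\label{dir}
There are constants $a,C_1,\varepsilon_0>0$ with the following property. Let
$\nu\geq1$ and $0<\varepsilon\leq\varepsilon_0$, and let $\mu$ be a smooth
probability measure with compact support in $\Omega$. Then there is
$\psi\in C^\infty(\overline\Omega)$ such that
$$
\psi\leq0,\qquad\int_B|\psi|\,\omega^n\leq C_1,\qquad
\alpha:=\theta+\varepsilon\omega+dd^c\psi>0,\qquad
\alpha^n\geq a\,e^{\psi/\nu}\mu .
$$
\end{Lm}
{\bf Proof.} Let $u_0$ solve the linear problem
${\rm tr}_\omega(\theta+\omega+dd^cu_0)=0$, $u_0|_{b\Omega}=0$. Put
$$
C_0=\max u_0\geq0,\qquad c_0=\int_B\theta^n>0,\qquad
a=\tfrac12c_0e^{-C_0},\qquad\varepsilon_0=\tfrac12e^{-C_0}.
$$
Consider the problem
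\begin{equation}\label{ma}
(\theta+\varepsilon\omega+dd^cu)^n=e^{u/\nu}(a\mu+\varepsilon^{n+1}\omega^n),
\qquad u|_{b\Omega}=0 .
\end{equation}
For $\underline u=A(\varphi-c)$ the left side is at least
$\varepsilon^n\omega^n$. If $A$ is large, the right side is at most
$\varepsilon^n\omega^n$, since $\varphi-c$ is bounded away from $0$ on
$\supp\mu$. So (\ref{ma}) has a solution $u\geq A(\varphi-c)$ with
$\alpha=\theta+\varepsilon\omega+dd^cu>0$. By the maximum principle
$u\leq u_0\leq C_0$.

Let $w$ be the envelope of $u$ from Lemma \ref{env}. On $\{w=u\}$ the form
$\beta=\theta+dd^cu$ is semipositive. Therefore, on this set,
$$
\beta^n+\varepsilon^n\omega^n\leq(\beta+\varepsilon\omega)^n
\leq e^{C_0}a\mu+\varepsilon^n\omega^n .
$$
It follows that $\int_\Omega\MA(w)\leq c_0/2$.

We claim that $\sup_Bw\geq-1$. The function $A(\varphi-c)$ is $\theta$-psh, so
$w\geq A(\varphi-c)$, and $\max(w,-1)=w$ outside a compact subset of $\Omega$. If
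$w<-1$ on $B$, then $\MA(\max(w,-1))=\theta^n$ on $B$, and (P3) gives
$\int_\Omega\MA(w)\geq c_0$. This is a contradiction.

Since $w\leq u\leq C_0$, we get $\sup_Bu\geq-1$. By (P2), $\int_B|u|\,\omega^n$ is
bounded independently of $\nu$, $\varepsilon$, $\mu$. Take $\psi=u-C_0$.
\hfill$\Box$

\medskip
\noindent{\bf 2.3.} We keep $\Omega$ and $C_1$ as above.

\begin{Proposition}\label{key}
Let $G\subset\subset\Omega$ be open. There is $b\in(0,1]$ such that for every
integer $\nu\geq1$ there are $\theta$-psh functions $v_\nu,\psi_\nu$ on $\Omega$
with
\begin{equation}\label{norm}
-1\leq v_\nu\leq0,\qquad\psi_\nu\leq0,\qquad\int_B|\psi_\nu|\,\omega^n\leq C_1,
\end{equation}
and, in the sense of currents,
\begin{equation}\label{spread}
\theta+dd^cv_\nu\geq b\,\nu^{-n}\Bigl(1+\frac{\psi_\nu}{\nu}\Bigr)\omega
\qquad\text{on}\ G .
\end{equation}
\end{Proposition}
{\bf Proof.} The pairs $(v,\psi)$ of $\theta$-psh functions satisfying
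(\ref{norm}) form a convex set ${\cal C}$, which is compact in $L_{1,loc}(\Omega)$
by (P2). Let $\Theta\geq0$ be a smooth $(n-1,n-1)$-form with compact support in
$G$. It defines a continuous affine function on ${\cal C}$,
$$
\ell_\Theta(v,\psi)=\int\Bigl(\theta+dd^cv-b\,\nu^{-n}
\Bigl(1+\frac\psi\nu\Bigr)\omega\Bigr)\wedge\Theta .
$$
We first find $b$, independent of $\nu$ and $\Theta$, such that
\begin{equation}\label{one}
\max_{\cal C}\ell_\Theta\geq0\qquad\text{for every}\ \Theta .
\end{equation}
We may assume that $\mu=\omega\wedge\Theta$ has mass $1$. Let $\psi_\varepsilon$
and $\alpha$ be given by Lemma \ref{dir}. We shall produce a smooth function
$v_\varepsilon$ with values in $[-1,0]$ such that
$\hat\alpha:=\theta+\varepsilon\omega+dd^cv_\varepsilon\geq0$ and
\begin{equation}\label{eps}
\int\hat\alpha\wedge\Theta\geq b\,\nu^{-n}\int\Bigl(1+\frac{\psi_\varepsilon}
{\nu}\Bigr)d\mu .
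\end{equation}

If $\int\psi_\varepsilon\,d\mu\leq-\nu$, take $v_\varepsilon=0$. Otherwise the set
$S=\{\psi_\varepsilon>-2\nu\}$ has $\mu(S)\geq1/2$. Choose a smooth convex
nondecreasing function $h\geq-3\nu$ with $h(t)=t$ for $t\geq-2\nu$, and put
$v_\varepsilon=h(\psi_\varepsilon)/(3\nu)$. Since $0\leq h'\leq1$, we have
$\hat\alpha>0$ on $\Omega$ and $\hat\alpha\geq\alpha/(3\nu)$ on $S$. Thus
$$
\hat\alpha^n\geq(3\nu)^{-n}a\,e^{-2}\mu\qquad\text{on}\ S .
$$
Let $\lambda$ be the least eigenvalue of $\hat\alpha$ with respect to $\omega$.
Then $\lambda^{-1}\hat\alpha^n\leq(\hat\alpha+\omega)^n$. As
$|v_\varepsilon|\leq1$, (P1) gives
$$
\int_S\lambda^{-1}d\mu\leq\frac{(3\nu)^ne^2}{a}\int_G(\hat\alpha+\omega)^n
\leq C\nu^n,
$$
where $C\geq1$ does not depend on $\nu$, $\varepsilon$, $\Theta$. By the
Cauchy--Schwarz inequality,
$$
\int\hat\alpha\wedge\Theta\geq\int_S\lambda\,d\mu\geq\frac{\mu(S)^2}{C\nu^n}
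\geq\frac1{4C\nu^n}.
$$
Since $\psi_\varepsilon\leq0$, this is (\ref{eps}) with $b=1/(4C)$. By (P2), along
a sequence $\varepsilon\to0$ the pairs $(v_\varepsilon,\psi_\varepsilon)$ converge
in $L_{1,loc}$ to a point of ${\cal C}$. This proves (\ref{one}).

Now take finitely many forms $\Theta_1,\dots,\Theta_m$. The image of ${\cal C}$
under $(\ell_{\Theta_1},\dots,\ell_{\Theta_m})$ is compact and convex. If it
missed the closed positive orthant, there would be numbers $t_i\geq0$ with
$\ell_{\sum t_i\Theta_i}<0$ on ${\cal C}$, contrary to (\ref{one}). So the closed
sets $\{\ell_\Theta\geq0\}\subset{\cal C}$ have the finite intersection property.
A point common to all of them satisfies (\ref{spread}). \hfill$\Box$

\medskip
Below we use that a current which dominates each of countably many forms
$\lambda_k\omega$, with $\lambda_k\in L_{1,loc}$, also dominates
$(\sup_k\lambda_k)\omega$. This follows from its Lebesgue decomposition.

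\begin{Proposition}\label{glob}
There are a locally bounded $\theta$-psh function $v$ on $X$ and a measurable
function $\lambda:X\to[0,1]$ such that $\theta+dd^cv\geq\lambda\omega$ and
$\lambda^{-1}\in L_{p,loc}(X)$ for all $p<\infty$.
\end{Proposition}
{\bf Proof.} Let $G\subset\subset X$ be open. Choose a regular value $c$ such that
$G\subset\subset\Omega=X_c$ and $\varphi<c-2$ on $G$. With the functions of
Proposition \ref{key} put
$$
v_G=\tfrac12\sum_{\nu\geq1}\nu^{-2}v_\nu,\qquad
\lambda_G=\sup_{\nu\geq1}\ \tfrac b4\,\nu^{-n-2}\,
{\bf 1}_{G\cap\{\psi_\nu\geq-\nu/2\}} .
$$
Then $-1\leq v_G\leq0$ and $\theta+dd^cv_G\geq\lambda_G\omega$ on $\Omega$. By
(P2), the subset of $G$ where $\lambda_G<\frac b4\nu^{-n-2}$ has volume at most
$Ce^{-a_0\nu/2}$. Hence $\lambda_G^{-1}\in L_p(G)$ for all $p<\infty$.

Let $\tilde v_G=\max(v_G,\varphi-c+1)$ on $\Omega$ and $\tilde v_G=\varphi-c+1$
elsewhere. This function is $\theta$-psh on $X$ and equals $v_G$ on $G$. Also
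$|\tilde v_G|\leq C_G(1+\varphi)$ for some $C_G\geq1$. Take an exhaustion $(G_k)$
of $X$ and set $t_k=2^{-k}/C_{G_k}$, $k\geq1$. Then
$v=\sum t_k\tilde v_{G_k}$ and $\lambda=\sup t_k\lambda_{G_k}$ are as required.
\hfill$\Box$

\medskip
\noindent{\bf 2.4.} Let $Z$ be a compact subset of an open set $W\subset X$. Fix
finitely many concentric coordinate balls
$U_i^0\subset\subset U_i\subset\subset U_i^1\subset\subset W$ such that the
$U_i^0$ cover $Z$. Fix a smooth radial probability kernel supported in
$\{1/2\leq|z|\leq1\}$. For a function $f$ on $W$ let $f_{i,t}$ be its convolution
with this kernel at scale $t$, taken in the $i$-th chart.

\begin{Lm}\label{reg}
Let $v$ be bounded and $\theta$-psh on $W$, with $\theta+dd^cv\geq\lambda\omega$
for a measurable $\lambda:W\to[0,1]$. For small $t>0$ there are smooth functions
$v_t$ near $Z$ and positive numbers $\varepsilon_t\to0$ such that at each
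$x\in Z$
$$
\max_{i:\,x\in U_i}|v_t-v_{i,t}|\leq\varepsilon_t,\qquad
\theta+\varepsilon_t\omega+dd^cv_t\geq
\Bigl(\min_{i:\,x\in U_i}\lambda_{i,t}\Bigr)\omega .
$$
In particular, $v_t\to v$ boundedly and pointwise on $Z$.
\end{Lm}
{\bf Proof.} Since $\theta$ and $\omega$ are smooth, convolution gives
$\theta+dd^cv_{i,t}\geq(\lambda_{i,t}-O(t))\omega$ on $\overline U_i$.

Next, $v_{i,t}-v_{k,t}\to0$ uniformly on $\overline U_i\cap\overline U_k$. This is
shown in [BK], and we recall the reason. Adding a smooth function, we may assume
that $v$ is psh. Its maximum $\hat v_t(x)$ over the ball of radius $t$ about $x$
is bounded, increasing and convex in $\log t$. Hence
$\hat v_{At}-\hat v_t\to0$ uniformly for each fixed $A$. By Harnack's inequality
the mean of $v$ over the sphere of radius $t$ differs from $\hat v_t$ by at most
$C(\hat v_t-\hat v_{t/2})$. Finally, balls in two charts are nested up to a fixed
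factor.

Let $d_t\to0$ be positive bounds for these differences. Choose smooth functions
$\eta_i$ with values in $[-1,0]$, equal to $0$ on $U_i^0$ and to $-1$ near $bU_i$.
On $\bigcup U_i^0$ let $v_t(x)$ be the regularized maximum, of width $d_t$, of the
numbers $v_{i,t}(x)+4d_t\eta_i(x)$ with $x\in U_i$, see [D3, Ch.~I, \S5]. Near
$bU_i$ the $i$-th entry does not contribute, so $v_t$ is smooth. The complex
Hessian of a regularized maximum dominates a convex combination of the Hessians
of its entries. The lemma follows with $\varepsilon_t=C(t+d_t)$. \hfill$\Box$

\begin{Proposition}\label{met}
Let $Y=X_c$. There are complete hermitian metrics $\alpha_j$ on $Y$, smooth
functions $\chi_j:Y\to[0,1]$ and numbers $b_j>0$, $j\geq1$, such that
\begin{itemize}
\item[(a)] $\alpha_j=2\theta+\delta_j\omega+dd^cu_j$, where $0<\delta_j\leq3$ and
the $u_j$ are locally uniformly bounded on $Y$;
\item[(b)] $|d\chi_j|_{\alpha_j}\leq1/j$, and the volume of $\{\chi_j\neq1\}$
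tends to $0$;
\item[(c)] on $\supp\chi_j$ one has $\alpha_j\geq b_j\omega$ and
$|d\alpha_j|_{\alpha_j}\leq1/j$.
\end{itemize}
\end{Proposition}
{\bf Proof.} Apply Proposition \ref{key} with
$\overline Y\subset G\subset\subset\Omega$ and a large $\nu$. The function
$p=\max(\psi_\nu-4,-\nu)$ is bounded and $\theta$-psh, and $p\leq-4$. By (P2) its
norm in $L_1(Y)$ is bounded independently of $\nu$. From (\ref{spread}) and
$\theta+dd^cv_\nu\geq0$ we get
$$
\theta+dd^cv_\nu\geq\lambda\omega\quad\text{on}\ G,\qquad
\lambda:=b\,\nu^{-n}(1+p/\nu)\in[0,1].
$$
Apply Lemma \ref{reg} on $Z=\overline Y$ to $v_\nu$ and to $p$, with the same
charts and the same $t$. Note that $\lambda_{i,t}=b\,\nu^{-n}(1+p_{i,t}/\nu)$.
For arbitrarily small $\varepsilon\in(0,1)$ we obtain smooth functions
$\tilde v$, $\tilde p$ near $\overline Y$ such that, on $\overline Y$,
$$
|\tilde v|\leq2,\qquad\tilde p\leq-3,\qquad
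\theta+\varepsilon\omega+dd^c\tilde p\geq0,
$$
\begin{equation}\label{pos}
\theta+\varepsilon\omega+dd^c\tilde v\geq b\,\nu^{-n}
\max\Bigl(1+\frac{\tilde p-1}{\nu},\,0\Bigr)\omega .
\end{equation}
Moreover, $\|\tilde p\|_{L_1(Y)}\leq C$ with $C$ independent of $\nu$ and
$\varepsilon$.

For $t\leq-3$ the function $\Phi(t)=1/\log(-t)$ satisfies $0<\Phi\leq1$,
$0<\Phi'\leq1$ and $\Phi''\geq(t\log(-t))^{-2}$. Hence, with
$\sigma=\log\log(-\tilde p)$,
$$
\theta+\varepsilon\omega+dd^c\Phi(\tilde p)\geq i\partial\sigma\wedge\dbar\sigma .
$$
The function $\kappa=-\log(c-\varphi)$ exhausts $Y$ and satisfies
$dd^c\kappa\geq i\partial\kappa\wedge\dbar\kappa$. Put
$$
\alpha=2\theta+3\varepsilon\omega+dd^c\bigl(\tilde v+\Phi(\tilde p)+\kappa\bigr).
$$
Then $\alpha\geq\varepsilon\omega$, $|\partial\sigma|_\alpha\leq1$ and
$|\partial\kappa|_\alpha\leq1$. So $\alpha$ is a complete metric of the form
required in (a).

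Fix a smooth function $h:{\mathbb R}\to[0,1]$ equal to $1$ on $(-\infty,1/2]$ and
to $0$ on $[1,\infty)$. Put $\sigma_\nu=\log\log(\nu/2)$ and
$\chi=h(\sigma/\sigma_\nu)$. Then $|d\chi|_\alpha\leq C/\sigma_\nu$. On
$\{\chi\neq1\}$ we have $-\tilde p>\exp\sqrt{\log(\nu/2)}$, so the volume of this
set tends to $0$ as $\nu\to\infty$, uniformly in $\varepsilon$. This gives (b).

On $\supp\chi$ we have $\tilde p\geq-\nu/2$, so
$\alpha\geq\frac14b\,\nu^{-n}\omega$ there by (\ref{pos}). Since
$d\alpha=3\varepsilon\,d\omega$, it follows that
$|d\alpha|_\alpha\leq C\varepsilon\,\nu^{3n/2}$ on $\supp\chi$. For each $j$
choose first $\nu$ large and then $\varepsilon$ small. \hfill$\Box$

\medskip
\noindent{\bf 2.5.} Let $Y$ be a complex manifold, not necessarily connected,
with a complete hermitian metric $\beta$. Let $V$ be a hermitian holomorphic
vector bundle on $Y$ with curvature $i\Theta_V$, and let $\Lambda$ be the adjoint
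of $\beta\wedge\cdot$\,. For a $(1,1)$-form $\gamma\geq0$ consider the operator
$T_\gamma=[\gamma,\Lambda]\geq0$ on $V$-valued $(n,q)$-forms, $q\geq1$. We write
$\langle T_\gamma^{-1}g,g\rangle$ for the least $H\in[0,\infty]$ such that
$|\langle g,\xi\rangle|^2\leq H\langle T_\gamma\xi,\xi\rangle$ for all $\xi$.

Diagonalizing two forms at a point gives the following facts, cf.\
[D3, Ch.~VIII, \S6]. If $\gamma\leq\beta$, then $T_\gamma\leq q$. If $q=1$ and $V$
is a line bundle, then
$\langle T_\gamma^{-1}g,g\rangle\,dV_\beta=|g|_\gamma^2$. If $\omega$ is another
hermitian metric and $\beta\geq\gamma\geq\lambda\omega$ with $\lambda>0$, then
\begin{equation}\label{mono}
\langle T_\gamma^{-1}g,g\rangle\,dV_\beta\leq|g|_\gamma^2\,dV_\gamma
\leq\lambda^{-q}|g|_\omega^2\,dV_\omega ,
\end{equation}
where the middle term is the usual norm and volume form of the metric $\gamma$.
Also, every $(n,k)$-form $e$, $k\geq0$, satisfies
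\begin{equation}\label{l1}
\Bigl(\int_Z|e|_\omega\,dV_\omega\Bigr)^2\leq
\int_Z|e|_\beta^2\,dV_\beta\cdot\int_Z(\beta+\omega)^n .
\end{equation}
Indeed, let $\beta_1,\dots,\beta_n$ be the eigenvalues of $\beta$ with respect to
$\omega$. In an $\omega$-orthonormal eigenbasis,
$|e|^2_\beta\,dV_\beta=\sum_J|e_J|^2\prod_{i\in J}\beta_i^{-1}\,dV_\omega$. Each
product $\prod_{i\in J}\beta_i$ is at most $\prod_i(1+\beta_i)$, and (\ref{l1})
follows from the Cauchy--Schwarz inequality.

\begin{Lm}\label{l2}
Let $\gamma$ be a continuous form with $0\leq\gamma\leq\beta$, let
$\chi:Y\to[0,1]$ be smooth, and let $0<s\leq1$. Suppose that
$|d\chi|_\beta\leq s$ on $Y$ and that, on $\supp\chi$,
$$
|d\beta|_\beta\leq s,\qquad
i\Theta_V\geq(\gamma-s\beta)\otimes{\rm Id}\quad\text{in the sense of Nakano}.
$$
Let $g$ be a $\dbar$-closed $V$-valued $(n,q)$-form with
$$
A:=\int_Y\langle T_\gamma^{-1}g,g\rangle\,dV_\beta<\infty,\qquad
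A':=\int_{\{\chi\neq1\}}\langle T_\gamma^{-1}g,g\rangle\,dV_\beta .
$$
Then $g=\dbar f+e$ with $\|f\|^2\leq(1+Cs)A$ and $\|e\|^2\leq C(sA+A')$. Here the
norms are $L_2$ norms for $\beta$, and $C$ depends only on $n$.
\end{Lm}
{\bf Proof.} Let $D'$ be the $(1,0)$-part of the Chern connection and
$\tau=[\Lambda,\partial\beta]$. The Bochner--Kodaira--Nakano identity for
hermitian metrics [D3, Ch.~VII, \S1] reads
$$
\Delta''=\Delta'+[i\Theta_V,\Lambda]+[D',\tau^*]-[\dbar,\overline\tau^*].
$$
Let $\xi$ be a smooth $(n,q)$-form with compact support, and put
${\cal D}(\xi)=\|\dbar\xi\|^2+\|\dbar^*\xi\|^2$. We pair the identity with
$\xi_0=\chi\xi$. We have $D'\xi_0=0$, and $|\tau|\leq Cs$ on $\supp\chi$.
Therefore
$$
{\cal D}(\xi_0)\geq\|D'^*\xi_0\|^2+(T_\gamma\xi_0,\xi_0)-qs\|\xi_0\|^2
-Cs\|\xi_0\|\bigl(\|D'^*\xi_0\|+{\cal D}(\xi_0)^{1/2}\bigr).
$$
Moreover, ${\cal D}(\xi_0)^{1/2}\leq{\cal D}(\xi)^{1/2}+Cs\|\xi\|$. With a new
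constant $C$ we get
\begin{equation}\label{apr}
(T_\gamma\chi\xi,\chi\xi)\leq(1+Cs){\cal D}(\xi)+Cs\|\xi\|^2 .
\end{equation}
Since $\beta$ is complete and $T_\gamma$ is bounded, (\ref{apr}) extends to all
$\xi\in{\rm Dom}\,\dbar\cap{\rm Dom}\,\dbar^*$, see [D3, Ch.~VIII, \S3].

From $T_\gamma\leq q$ we get $\|g\|^2\leq qA$ and $\|(1-\chi)g\|^2\leq qA'$. Let
$\xi\in{\rm Dom}\,\dbar^*$ and let $\xi_1$ be its orthogonal projection onto
${\rm Ker}\,\dbar$. Then $\dbar^*\xi_1=\dbar^*\xi$, $\|\xi_1\|\leq\|\xi\|$, and
$$
(g,\xi)=(g,\xi_1)=(g,\chi\xi_1)+((1-\chi)g,\xi_1).
$$
Applying (\ref{apr}) to $\xi_1$ we obtain
$$
|(g,\xi)|\leq\bigl((1+Cs)A\bigr)^{1/2}\|\dbar^*\xi\|
+\bigl((CsA)^{1/2}+(qA')^{1/2}\bigr)\|\xi\| .
$$
By the Hahn--Banach theorem there are $f$ and $e$ with the stated norms such that
$(g,\xi)=(f,\dbar^*\xi)+(e,\xi)$ for all such $\xi$. \hfill$\Box$

\section{Proofs.}

{\bf 3.1. Proof of Theorem \ref{te1}.} Let $\theta$ be a quasi-positive form on
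$X$ and $Y=X_c$. Lift the metrics $\alpha_j$ and the functions $\chi_j$ of
Proposition \ref{met} to the preimage $Y'\subset X'$. Passing to a subsequence,
we may assume that almost every point satisfies $\chi_j=1$ for all large $j$.

The metrics $\beta_j=\alpha_j+\gamma$ are complete on $Y'$ and dominate $\gamma$.
As $\gamma$ is closed, $d\beta_j=d\alpha_j$. Enlarging a metric decreases the
norms of forms, so Lemma \ref{l2} applies with $V=L$ and $s=1/j$. The number
$A=\int_{Y'}|g|_\gamma^2$ does not depend on $j$, and $A'\to0$ by dominated
convergence. Thus on $Y'$
$$
g=\dbar f_j+e_j,\qquad\int_{Y'}|f_j|^2\leq(1+o(1))A,\qquad
\int_{Y'}|e_j|^2_{\beta_j}\,dV_{\beta_j}\to0 .
$$
By Proposition \ref{met}\,(a) and (P1), the integrals
$\int_Z(\beta_j+\omega)^n$ are bounded for each compact $Z\subset Y'$. So
$e_j\to0$ in $L_{1,loc}$ by (\ref{l1}). A weak limit $f$ of the $f_j$ satisfies
$\dbar f=g$ on $Y'$ and $\int_{Y'}|f|^2\leq\int_{X'}|g|^2_\gamma$. Now let
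$c\to\infty$ and take a weak limit once more. \hfill$\Box$

\medskip
\noindent{\bf 3.2. Proof of Theorem \ref{te2}\,(a).} Let $\theta$ be the curvature
of $F$, and let $v$, $\lambda$ be as in Proposition \ref{glob}. Let $Y=X_c$, and
let $g$ be a smooth $\dbar$-closed $(n,q)$-form with values in $F\otimes E$,
defined near $\overline Y$. Let $\kappa$ be a smooth convex increasing function.
We first solve $\dbar f=g$ on $Y$.

Take $\alpha_j,\chi_j,b_j$ from Proposition \ref{met}. Apply Lemma \ref{reg} to
$v$ on $\overline Y$ at scales $t_j\to0$. This gives smooth functions $v_j$ and
numbers $\varepsilon_j$ with
$$
\gamma_j:=\theta+\varepsilon_j\omega+dd^cv_j\geq\lambda_j\omega,\qquad
\lambda_j(x):=\min_{i:\,x\in U_i}\lambda_{i,t_j}(x)>0 .
$$
Multiply the metric of $F\otimes E$ by $e^{-v_j-\kappa(\varphi)}$. The resulting
bundle $V_j$ has Nakano curvature at least $\gamma_j-\varepsilon_j\omega$. Put
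$\beta_j=\alpha_j+\gamma_j$. Then
$d\beta_j=d\alpha_j+\varepsilon_jd\omega$, and $\beta_j\geq b_j\omega$ on
$\supp\chi_j$. We choose $t_j$ so small, in terms of $b_j$, that
$$
\varepsilon_j\omega\leq\beta_j/j,\qquad|d\beta_j|_{\beta_j}\leq2/j
\qquad\text{on}\ \supp\chi_j .
$$
Then, for $j\geq2$, Lemma \ref{l2} applies to $V_j,\beta_j,\gamma_j,\chi_j$ with
$s=2/j$.

By Jensen's inequality, $\lambda_j^{-2q}$ is at most a finite sum of convolutions
of $\lambda^{-2q}$. Hence the functions $\lambda_j^{-q}$ are bounded in $L_2(Y)$.
They converge to $\lambda^{-q}$ almost everywhere, and therefore in $L_1(Y)$.
Also $v_j\to v$ boundedly. By (\ref{mono}) and Proposition \ref{met}\,(b), the
numbers $A$, $A'$ of Lemma \ref{l2} satisfy
$$
\limsup_{j\to\infty}A\leq I:=\int_Y\lambda^{-q}|g|_\omega^2\,
e^{-v-\kappa(\varphi)}dV_\omega<\infty,\qquad\lim_{j\to\infty}A'=0 .
$$
So $g=\dbar f_j+e_j$, where $\limsup\|f_j\|^2\leq I$ and $\|e_j\|\to0$ in the
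norms defined by $\beta_j$ and $V_j$.

The weights are uniformly bounded on $Y$, and $\int_Z(\beta_j+\omega)^n$ is
bounded for compact $Z\subset Y$ by (P1). By (\ref{l1}), $e_j\to0$ and the $f_j$
are bounded in $L_{1,loc}(Y)$. A subsequence of the $f_j$ converges to a current
$f$ with $\dbar f=g$. Dolbeault cohomology can be computed with currents, so
there is also a smooth solution on $Y$.

Let $q=1$ and let $g$ be defined on $X$. Since $\lambda^{-1}$ is locally
integrable, we can choose $\kappa$ so that the integral $I$, taken over all of
$X$, has a finite value $I_0$. The norm of an $(n,0)$-form does not involve
$\beta_j$. Hence the limit $f$ satisfies
$\int_Y|f|^2e^{-v-\kappa(\varphi)}\leq I_0$ for every $c$. Letting $c\to\infty$
and taking a weak limit, we solve $\dbar f=g$ on $X$.

Let $q\geq2$ and let $g$ be defined on $X$. Take an exhaustion
$Y_1\subset\subset Y_2\subset\subset\cdots$ by domains $X_c$, and smooth solutions
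$f_k$ of $\dbar f_k=g$ on $Y_k$. The form $f_{k+1}-f_k$ is closed on $Y_k$ and has
bidegree $(n,q-1)$ with $q-1\geq1$. By the first part of the proof it equals
$\dbar h$ on $Y_{k-1}$ for a smooth $h$. Replace $f_{k+1}$ by
$f_{k+1}-\dbar(\eta h)$, where $\eta\in C_0^\infty(Y_{k-1})$ equals $1$ on
$Y_{k-2}$. Doing this successively, we get $f_{k+1}=f_k$ on $Y_{k-2}$. The limit
solves $\dbar f=g$ on $X$. \hfill$\Box$

\medskip
\noindent{\bf 3.3. Proof of Corollary \ref{cor}.} By the maximum principle $X$ is
noncompact. Theorem \ref{te2}\,(a), with $F$ and $E$ trivial, gives $H^q(X,K)=0$
for $q\geq1$. In particular, $\dbar$ has closed range on $(n,\cdot)$-forms, and
Serre duality [Se] gives $H_c^q(X,{\cal O})=0$ for $q<n$.

Let $h$ be holomorphic outside a compact set, and let $\eta$ be a cut-off function
which vanishes near this set and equals $1$ outside a larger compact set. As
$H_c^1(X,{\cal O})=0$, we have $\dbar(\eta h)=\dbar u$ for some $u$ with compact
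support. Then $\eta h-u$ is holomorphic on $X$ and equals $h$ outside a compact
set. By the identity theorem this gives the extension property. Applied to
locally constant $h$, it shows that $X$ has one end. \hfill$\Box$

\medskip
\noindent{\bf 3.4. Proof of Theorems \ref{te2}\,(b) and \ref{te3}\,(a).} Both
follow from the next statement. Norms of jets are taken in coordinates and frames
lifted from $X$.

\begin{Proposition}\label{int}
Let $X$ and $F$ be as in Theorem \ref{te2}, and let $L$ be a semipositive line
bundle on $X$. Let $z_1,\dots,z_m$ be distinct points at which the curvature of
$F$ is positive, and let $d\geq0$. For all large $k$ and every covering $X'$ of
$X$, each square summable family of $d$-jets of $K\otimes F^k\otimes L$ at the
points of $\bigcup z_i'$ is realized by a holomorphic section $f$ on $X'$ with
$\int_{X'}|f|^2<\infty$.
\end{Proposition}
{\bf Proof.} Take disjoint small coordinate balls $U_i$ centred at the $z_i$, on
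whose closures the curvature of $F$ is positive. Let $\eta_i\in C_0^\infty(U_i)$
have values in $[0,1]$ and equal $1$ near $z_i$. For $0\leq s\leq1$ put
$$
w_s=(n+d)\sum_i\eta_i\log(|z|^2+s),
$$
where $z$ is the coordinate on $U_i$. Uniformly in $s$, the functions $w_s$ are
bounded above, are bounded on $\bigcup\supp d\eta_i$, and satisfy
$dd^cw_s\geq-C\omega$ on $\bigcup U_i$. They vanish elsewhere. So for large $k$
and all $s>0$ the bundle $F^k\otimes L$, with its metric multiplied by $e^{-w_s}$,
has curvature $\gamma_s\geq0$, and $\gamma_s\geq\omega$ on $\bigcup U_i$.

On each sheet over $U_i$ represent the given jet by a polynomial of degree at
most $d$ and multiply it by $\eta_i$. This gives a smooth square integrable
section $f_0$ on $X'$. For $g=\dbar f_0$ the integrals
$\int|g|^2_{\gamma_s}e^{-w_s}$ are bounded independently of $s$. By Theorem
\ref{te1} there are $u_s$ with $\dbar u_s=g$ and $\int|u_s|^2e^{-w_s}\leq C$.

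The weights $w_s$ decrease to $w_0$ as $s\to0$. Hence a weak limit $u$ satisfies
$\dbar u=g$ and $\int|u|^2e^{-w_0}\leq C$. Near each point of $\bigcup z_i'$ the
section $u$ is holomorphic and $|u|^2|z|^{-2(n+d)}$ is integrable, so its $d$-jet
there is zero. Take $f=f_0-u$. \hfill$\Box$

\medskip
For Theorem \ref{te2}\,(b) take $X'=X$, $m=d=1$ and $L$ trivial. We get sections
$s_0,\dots,s_n$ with $s_0(z)\neq0$ such that the $s_i/s_0$ are coordinates at $z$.
These meromorphic functions are algebraically independent.

For Theorem \ref{te3}\,(a) take $X=M$ and $d=0$. By the definition of the core,
a finite sum gives a smooth psh function $\psi$ on $M$, bounded above, which is
strictly psh at all the $z_i$. Let $F$ be the trivial bundle with the metric
$e^{-\psi}$. The proposition gives an interpolating section $f$ of $K\otimes L$
with $\int_{M'}|f|^2e^{-k\psi}<\infty$. Since $\psi$ is bounded above,
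$f\in H^2(M',K\otimes L)$. \hfill$\Box$

\medskip
\noindent{\bf 3.5. Proof of Theorem \ref{te3}\,(b).} Let $y\in bM'$ lie over a
strongly pseudoconvex point $x$, and put $\theta=dd^ce^\rho$. Take a small
coordinate ball $U=\{|z|<2R\}$ centred at $x$, on which $\theta>0$ and
$K\otimes L$ has a holomorphic frame $\sigma$. Let $Q$ be the Levi polynomial of
$e^\rho-1$ at $x$. If $R$ is small, there is $c>0$ such that
$$
e^\rho-1\geq{\rm Re}\,Q+c|z|^2\qquad\text{on}\ U,\qquad Q(0)=0 .
$$
Choose a small $t>0$ with $e^t-1\leq cR^2/8$, and let $X=\{\rho<t\}$. This is a
noncompact weakly 1-complete neighbourhood of $\overline M$, and $\theta$ is
quasi-positive on it. We have ${\rm Re}\,Q\leq-cR^2/8$ on
$X\cap\{R/2\leq|z|\leq R\}$, and ${\rm Re}\,Q<-c|z|^2$ on $M\cap U$.

Identify $U$ with the sheet over it which contains $y$. Let $\eta$ be a smooth
function supported in $\{|z|\leq R\}$ and equal to $1$ for $|z|\leq R/2$. Then
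$$
g=\log(-Q)\,\dbar\eta\wedge\sigma,
$$
extended by zero, is a bounded smooth $\dbar$-closed form on $X'$. It is supported
in one sheet, in a set where $\theta$ is uniformly positive. Apply Theorem
\ref{te1} to $L$ with its metric multiplied by $\exp(-e^\rho)$. We obtain a square
integrable $u$ on $X'$ with $\dbar u=g$.

Cover $\overline M$ by finitely many coordinate balls whose doubles are relatively
compact in $X$. On each sheet over such a ball the interior estimate for $\dbar$
bounds $|u|$ by $C(\|u\|_{L_2}+\sup|g|)$, with $C$ independent of the sheet. So
$u$ is bounded on $M'$. The section
$$
f=\eta\log(-Q)\,\sigma-u
$$
is holomorphic on $M'$. On $M\cap U$ we have $c|z|^2\leq|Q|\leq C|z|$. Hence $f$ is
square integrable, tends to infinity at $y$, and is bounded off every
neighbourhood of $y$. \hfill$\Box$

\medskip
\noindent{\bf 3.6. Proof of Theorem \ref{te4}.} Take a small coordinate ball $U$
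centred at $x$, a holomorphic frame $\sigma$ of $K\otimes L$ on $U$, and a Levi
polynomial $Q$ with $Q(0)=0$ and ${\rm Re}\,Q\leq-2c|z|^2$ on
$\overline M\cap U$, where $c>0$. Let $h$ be a smooth convex function which
vanishes on $(-\infty,-a]$ and has $h'>0$ on $(-a,\infty)$. If $a>0$ is small, then
$$
\psi=h({\rm Re}\,Q+c|z|^2)
$$
vanishes on $M$ near $bU$. It therefore extends by zero to a bounded smooth psh
function on $M$. For a small neighbourhood $U_0\subset\subset U$ of $x$ the form
$dd^c\psi$ is uniformly positive on $M\cap U_0$. In particular, it is
quasi-positive on $M$.

Let $\eta\in C_0^\infty(U_0)$ equal $1$ near $x$. The form
$g=Q^{-n}\,\dbar\eta\wedge\sigma$ is bounded on $M$ and supported in $U_0$. Theorem
\ref{te1}, applied to $X=X'=M$ and to $L$ with the additional weight $e^{-\psi}$,
gives a square integrable $u$ with $\dbar u=g$. The section
$f=\eta\,Q^{-n}\sigma-u$ is holomorphic on $M$. The domain $M$ contains a cone with
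vertex $x$, and $|Q|\leq C|z|$. So $f$ is not square integrable on the
intersection of $M$ with any neighbourhood of $x$, and hence is unbounded there.
For $L=K^{-1}$ the section $f$ is a function. \hfill$\Box$

\begin{thebibliography}{TCM}
\bibitem[BT]{BT} E. Bedford and B. A. Taylor, A new capacity for plurisubharmonic
functions, Acta Math. 149 (1982), 1--40.
\bibitem[BK]{BK} Z. B\l ocki and S. Ko\l odziej, On regularization of
plurisubharmonic functions on manifolds, Proc. Amer. Math. Soc. 135 (2007),
2089--2093.
\bibitem[Bo]{Bo} T. Bouche, In\'egalit\'es de Morse pour la $d''$-cohomologie sur
une vari\'et\'e holomorphe non compacte, Ann. Sci. \'Ecole Norm. Sup. 22 (1989),
501--513.
\bibitem[Br]{Br} A. Brudnyi, On holomorphic $L_2$ functions on coverings of
strongly pseudoconvex manifolds, Publ. RIMS 43 (2007), 963--976.
\bibitem[Ch]{Ch} I. Chiose, The K\"ahler rank of compact complex manifolds,
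J. Geom. Anal. 26 (2016), 603--615.
\bibitem[D1]{D1} J.-P. Demailly, Estimations $L^2$ pour l'op\'erateur $\dbar$ d'un
fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e
k\"ahl\'erienne compl\`ete, Ann. Sci. \'Ecole Norm. Sup. 15 (1982), 457--511.
\bibitem[D2]{D2} J.-P. Demailly, Champs magn\'etiques et in\'egalit\'es de Morse
pour la $d''$-cohomologie, Ann. Inst. Fourier 35 (1985), 189--229.
\bibitem[D3]{D3} J.-P. Demailly, Complex Analytic and Differential Geometry,
online book, version of 2012.
\bibitem[DP]{DP} J.-P. Demailly and M. P\u aun, Numerical characterization of the
K\"ahler cone of a compact K\"ahler manifold, Ann. of Math. 159 (2004),
1247--1274.
\bibitem[DF]{DF} K. Diederich and J. E. Forn\ae ss, A smooth pseudoconvex domain
without pseudoconvex exhaustion, Manuscripta Math. 39 (1982), 119--123.
\bibitem[DO]{DO} K. Diederich and T. Ohsawa, A Levi problem on two-dimensional
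complex manifolds, Math. Ann. 261 (1982), 255--261.
\bibitem[GR]{GR} H. Grauert and O. Riemenschneider, Verschwindungss\"atze f\"ur
analytische Kohomologiegruppen auf komplexen R\"aumen, Invent. Math. 11 (1970),
263--292.
\bibitem[GHS]{GHS} M. Gromov, G. Henkin and M. Shubin, Holomorphic $L^2$ functions
on coverings of pseudoconvex manifolds, Geom. Funct. Anal. 8 (1998), 552--585.
\bibitem[GuL]{GuL} B. Guan and Q. Li, Complex Monge--Amp\`ere equations and
totally real submanifolds, Adv. Math. 225 (2010), 1185--1223.
\bibitem[GL]{GL} V. Guedj and C. H. Lu, Quasi-plurisubharmonic envelopes 2:
bounds on Monge--Amp\`ere volumes, Algebr. Geom. 9 (2022), 688--713.
\bibitem[GZ]{GZ} V. Guedj and A. Zeriahi, Degenerate Complex Monge--Amp\`ere
Equations, EMS Tracts in Math. 26, 2017.
\bibitem[HST]{HST} T. Harz, N. Shcherbina and G. Tomassini, On defining functions
and cores for unbounded domains I, Math. Z. 286 (2017), 987--1002.
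\bibitem[KO]{KO} Y. Kusakabe and T. Ohsawa, Holomorphic interpolation and the Levi
problem, arXiv:2611.10807.
\bibitem[L]{L} A. Lamari, Courants k\"ahl\'eriens et surfaces compactes, Ann.
Inst. Fourier 49 (1999), 263--285.
\bibitem[MM]{MM} X. Ma and G. Marinescu, Holomorphic Morse Inequalities and
Bergman Kernels, Progr. Math. 254, Birkh\"auser, 2007.
\bibitem[N]{N} S. Nakano, Vanishing theorems for weakly 1-complete manifolds II,
Publ. RIMS 10 (1974), 101--110.
\bibitem[NR]{NR} T. Napier and M. Ramachandran, The Bochner--Hartogs dichotomy for
weakly 1-complete K\"ahler manifolds, Ann. Inst. Fourier 47 (1997), 1345--1365.
\bibitem[Se]{Se} J.-P. Serre, Un th\'eor\`eme de dualit\'e, Comment. Math. Helv.
29 (1955), 9--26.
\bibitem[S1]{S1} Y.-T. Siu, A vanishing theorem for semipositive line bundles over
non-K\"ahler manifolds, J. Differential Geom. 19 (1984), 431--452.
\bibitem[S2]{S2} Y.-T. Siu, Some recent results in complex manifold theory related
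to vanishing theorems for the semipositive case, Arbeitstagung Bonn 1984, Lecture
Notes in Math. 1111, Springer, 1985, 169--192.
\bibitem[T]{T} K. Takegoshi, A generalization of vanishing theorems for weakly
1-complete manifolds, Publ. RIMS 17 (1981), 311--330.
\bibitem[TCM]{TCM} R. Todor, I. Chiose and G. Marinescu, Morse inequalities for
covering manifolds, Nagoya Math. J. 163 (2001), 145--165.
\end{thebibliography}
\end{document}
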